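\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}

\title{Primitive group rings for $C^*$--simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group algebra of a non-trivial countable $C^*$--simple group
is primitive over every field. In particular, the semiprimitivity problem has a
positive answer for these groups in all characteristics. More generally, every
countable strongly prime group ring of a non-amenable group is primitive. We
also show that there is a finitely generated group whose modular group algebra
is prime and has non-zero Jacobson radical, contrary to a conjecture of Passman.
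\end{abstract}

How many irreducible representations does an infinite group have over a given
field? Two classical ways to make this precise are to ask whether the group
algebra is \emph{primitive}, meaning that it has a faithful simple right module,
and whether it is \emph{semiprimitive}, meaning that its Jacobson radical $J$
(the common annihilator of all simple modules) is zero.

The second question is known as the semiprimitivity problem. Amitsur \cite{Am}
proved that $J(KG)=0$ for every group $G$ when $K$ has characteristic $0$ and is
not algebraic over $\bbQ$. The case $K=\bbQ$ has been open since then. In
characteristic $p$, Passman conjectured that for finitely generated $G$ the
radical $J(KG)$ is the sum of the nilpotent ideals. This is known for solvable
groups and for linear groups; see \cite{P2,P3}.

As for the first question, primitive group algebras were discovered by Formanek
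and Snider \cite{FS}, and Roseblade \cite{Ro} determined the polycyclic ones.
Among non-amenable groups, primitivity has been established for free products
\cite{Fo}, for many amalgams \cite{Bal,AN}, and for non-elementary torsion-free
hyperbolic groups \cite{So}. Abbott and Dahmani \cite{AD} extended it to all
countable acylindrically hyperbolic groups with no non-trivial finite normal
subgroup. These arguments rely on free subgroups. In \cite{AD}, a single
ping-pong property, $P_{naive}$, yields both the primitivity of the group ring
and the \emph{$C^*$--simplicity} of the group, that is, the simplicity of its
reduced $C^*$--algebra.

Here we show that the second of these conclusions implies the first.

\begin{thm}\label{main1}
Let $G$ be a non-trivial $C^*$--simple group.
\begin{enumerate}
\item The group ring $RG$ is semiprimitive for every domain $R$.
\item If $G$ is countable, then $RG$ is primitive whenever $R$ is a countable
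domain or a field of any cardinality.
\end{enumerate}
\end{thm}

Besides the groups of \cite{AD}, this covers all linear groups with trivial
amenable radical \cite{BKKO}, such as $\operatorname{PSL}_n(\bbZ)$ and
$\operatorname{PSL}_n(\bbQ)$, and Thompson's group $V$ \cite{LM}. It also covers
groups with no free subgroups, such as free Burnside groups of large odd
exponent \cite{OO} and Tarski monsters \cite{KK}. The characteristic is allowed
to divide the exponent.

Theorem \ref{main1} comes from a statement about all non-amenable groups. A
\emph{crossed product} over $G$ is a $G$--graded ring
$\Lambda=\bigoplus_{g\in G}\Lambda_g$ with $1\neq0$ in which each $\Lambda_g$
contains a unit $\bar g$. Group rings and twisted group rings are examples. Call
an ideal \emph{insulated} if it contains a finite subset whose right annihilator
in the ring is zero. Following Handelman and Lawrence \cite{HL}, a ring is
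\emph{strongly prime} if all of its non-zero ideals are insulated. Domains,
simple rings and prime Goldie rings are strongly prime.

\begin{thm}\label{main2}
Let $\Lambda$ be a crossed product over a non-amenable group. Given countably
many insulated ideals of $\Lambda$, there is a simple right $\Lambda$--module on
which none of them acts as zero.

In particular, if $\Lambda$ is strongly prime then it is semiprimitive, and if
it is also countable then it is primitive.
\end{thm}

The proof measures an element of $\Lambda$ by the size of its support, viewed in
the Furstenberg boundary of the group. We first show that an insulated ideal
contains finitely many elements which cannot all shrink a support by much. We
then use error-correcting codes to build two matrices over $\Lambda$ which
expand all supports independently of each other. These matrices take the place
of a ping-pong pair, and they exist even when the group is a torsion group.

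Theorem \ref{main2} has consequences beyond $C^*$--simple groups.

\begin{cor}\label{main3}
Let $G$ be a countable non-amenable group and $K$ a countable field.
\begin{enumerate}
\item If $KH$ is a domain for every amenable subgroup $H\leq G$, then $KG$ is
primitive. This applies, for instance, to all left-orderable $G$.
\item If $G$ is finitely generated and linear in characteristic $0$, then $KG$
is primitive if and only if $G$ has no non-trivial finite normal subgroup.
\item In all cases, $KG$ has an infinite-dimensional simple module.
\end{enumerate}
\end{cor}

It is an old question whether a finitely generated group for which $J(KG)$ is
the augmentation ideal must be finite (see \cite{P2}). Theorem \ref{main2} shows
that such a group is amenable. This excludes all Golod--Shafarevich groups
\cite{Er}.

Finally, one cannot weaken ``strongly prime'' to ``prime'' in Theorem
\ref{main2}. The reason is that Passman's conjecture fails, already for some
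groups of intermediate growth constructed by Bartholdi and Erschler \cite{BE}.
We have not seen this consequence of their work recorded.

\begin{thm}\label{main4}
For every prime $p$ there is a finitely generated group $W$ such that, for every
field $K$ of characteristic $p$, the algebra $KW$ is prime and $J(KW)\neq0$.
\end{thm}

We do not settle the semiprimitivity problem over $\bbQ$ for arbitrary groups.
The remaining cases are discussed at the end of Section \ref{sec:pingpong}.

\subsection*{Acknowledgments}

Several ideas below are borrowed. Obtaining primitivity from a one-sided ideal
that is comaximal with all non-zero ideals goes back to Formanek \cite{Fo}.
Lemma \ref{lem:average} is the standard boundary form of Powers' averaging; see
\cite{Ha}. Bartholdi and Kielak \cite{BK} constructed injective module maps
$(KG)^n\to(KG)^{n-1}$ for non-amenable $G$. Proposition \ref{prop:pair} is a
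quantitative version of this phenomenon, and it is the closest point of contact
with earlier work. Its proof combines Reed--Solomon codes with an expander, in
the manner of Alon, Edmonds and Luby \cite{AEL}. Families of algebraic integers
with invertible differences are Lenstra's exceptional sequences \cite{Le}.

\section{Supports in the boundary}\label{sec:supports}

This section sets up the notion of support that we use, and relates it to
insulated ideals.

Let $G$ be a non-amenable group. A \emph{$G$--boundary} is a compact Hausdorff
$G$--space such that the weak$^*$ closure of the orbit of any probability
measure contains all Dirac masses. Let $X$ be the universal one, the Furstenberg
boundary. We use the following facts from \cite{KK} and
\cite[Sections 2 and 3]{BKKO}.
\begin{enumerate}[label=(B\arabic*)]
\item Since $G$ is non-amenable, $X$ has more than one point. Hence it carries
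no invariant probability measure.
\item The stabilizer of every point of $X$ is amenable.
\item The fixed point set in $X$ of every element of $G$ is open.
\item The group $G$ is $C^*$--simple if and only if it acts freely on $X$.
\end{enumerate}

\begin{lem}\label{lem:average}
Let $U\subset X$ be open and non-empty, and let $\epsilon>0$. There are
$t_1,\dots,t_r\in G$, with $r\geq2$, such that for every $x\in X$ at most
$\epsilon r$ of the indices $i$ satisfy $t_ix\notin U$.
\end{lem}

\begin{proof}
Choose a continuous function $f\colon X\to[0,1]$ that vanishes outside $U$ and
takes the value $1$. Let $\mathcal C$ be the convex hull of the functions
$x\mapsto f(tx)$, for $t\in G$. Suppose that no member of $\mathcal C$ is
everywhere greater than $1-\epsilon$. By the Hahn--Banach theorem there is then
a probability measure $\mu$ with $\int f(tx)\,d\mu(x)\leq1-\epsilon$ for all
$t$. This is impossible, because translates of $\mu$ accumulate at the Dirac
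mass of a point where $f=1$.

So some member of $\mathcal C$ is everywhere greater than $1-\epsilon$, and we
may take its coefficients to be rational. Allowing repetitions, we write it as
$\frac1r\sum_{i=1}^r f(t_ix)$ with $r\geq2$. These $t_i$ are as required.
\end{proof}

Fix a point $z\in X$. Let $H$ be its stabilizer and $\Omega=Gz$ its orbit. Let
$\Lambda$ be a crossed product over $G$. For $x\in\Omega$ put
\[
\Lambda^x=\bigoplus_{g\,:\,gz=x}\Lambda_g .
\]
Then $\Lambda=\bigoplus_{x\in\Omega}\Lambda^x$ and
$\Lambda_g\Lambda^x\subset\Lambda^{gx}$. The summand $\Lambda^z$ is a subring,
which we denote by $\Lambda_H$. If $\Lambda=RG$, then $\Lambda_H=RH$.

For $n\geq1$, we view $\Lambda^n$ as the right $\Lambda$--module of column
vectors. Matrices over $\Lambda$, and elements of $\Lambda$, act on it from the
left. A vector $y\in\Lambda^n$ has components $y_x\in(\Lambda^x)^n$, and we set
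\[
\supp y=\{x\in\Omega\mid y_x\neq0\},\qquad |y|=\#\supp y .
\]
Clearly $|y+y'|\leq|y|+|y'|$. We reserve the word \emph{degree} for the grading
by $G$.

Here is the fact about ideals that we need.

\begin{prop}\label{prop:insulated}
For an ideal $I$ of $\Lambda$, the following are equivalent.
\begin{enumerate}
\item The ideal $I$ is insulated.
\item There are $a_1,\dots,a_q\in I$ whose components in $\Lambda_H$ have zero
common right annihilator in $\Lambda_H$.
\item There are $b_1,\dots,b_l\in I$ such that
$\sum_{i=1}^l|b_iy|\geq|y|$ for all $n$ and all $y\in\Lambda^n$.
\end{enumerate}
\end{prop}

\begin{proof}
It is clear that (3) implies (1).

Assume (1), and let $A\subset I$ be a finite set with zero right annihilator.
For each $a\in A$ and each $x\in\supp a$, choose $g\in G$ with $gz=x$. The
element $\bar g^{-1}a$ lies in $I$, and its component in $\Lambda_H$ is
$\bar g^{-1}a_x$. An element of $\Lambda_H$ that is killed by all of these
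components is killed by every $a\in A$, so it is zero. This gives (2).

Now assume (2). Write $a_j=a_j'+a_j''$, where $a_j'$ is the component in
$\Lambda_H$. Since $\Lambda$ is free as a left $\Lambda_H$--module, no non-zero
vector of $\Lambda^n$ is killed by all the $a_j'$. Let $F_0\subset H$ be the set
of degrees occurring in the $a_j'$, and let $F\subset G\setminus H$ be the set
of degrees occurring in the $a_j''$. Both sets are finite. By (B3), there is an
open neighborhood $U$ of $z$ which is fixed pointwise by $F_0$ and satisfies
$gU\cap U=\emptyset$ for all $g\in F$. Apply Lemma \ref{lem:average} to $U$ with
$\epsilon=\frac1{2(\#F+1)}$. We will show that the elements $a_j\bar t_i\in I$
satisfy (3).

Let $y\in\Lambda^n$ and $S=\supp y$. Consider the pairs $(s,i)$ with $s\in S$
and $1\leq i\leq r$. Call such a pair \emph{bad} if $t_is\notin U$. There are at
most $\epsilon r|y|$ bad pairs. Call a pair \emph{clean} if it is not bad and
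\[
t_i^{-1}g^{-1}t_is\notin S\qquad\text{for all } g\in F .
\]
Suppose that $(s,i)$ is neither bad nor clean. Then $s'=t_i^{-1}g^{-1}t_is$ lies
in $S$ for some $g\in F$. We have $t_is'\in g^{-1}U$, which is disjoint from
$U$, so $(s',i)$ is bad. Moreover, $(s,i)$ is determined by $(s',i)$ and $g$.
The number of clean pairs is therefore at least
\[
\bigl(1-(\#F+1)\epsilon\bigr)\,r|y|=r|y|/2\geq|y| .
\]

Let $(s,i)$ be clean and put $x=t_is\in U$. We compute the component of
$a_j\bar t_iy$ at $x$. The part of $a_j$ of degree $g$ contributes its product
with $(\bar t_iy)_{g^{-1}x}$. For $g\in F$ this vanishes, because the pair is
clean. For $g\in F_0$ we have $g^{-1}x=x$. Hence
\[
(a_j\bar t_iy)_x=a_j'\,\bar t_i\,y_s ,
\]
which is non-zero for at least one $j$. For fixed $i$, different $s$ give
different $x$. So $\sum_{i,j}|a_j\bar t_iy|$ is at least the number of clean
pairs, and (3) follows.
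\end{proof}

\section{Ping-pong with every ideal}\label{sec:pingpong}

We keep the notation of Section \ref{sec:supports}.

\begin{prop}\label{prop:pair}
There are $n\geq1$ and matrices $u,v\in M_n(\Lambda)$ such that
\[
|uy+vy'|\geq3\,(|y|+|y'|)\qquad\text{for all } y,y'\in\Lambda^n .
\]
\end{prop}

\begin{proof}
We begin by choosing some group elements. An invariant mean on $\Omega$ would
give an invariant probability measure on $X$. So by (B1), the permutation
representation $\pi$ of $G$ on $\ell^2(\Omega)$ has no almost invariant vectors.
Hence the average of $\pi$ over some finite symmetric subset containing $1$ has
norm less than $1$. Taking a power of this operator, and repeating terms if
necessary, we find $d\geq1$ and elements $t_1,\dots,t_N\in G$, with $N=10d$,
such that
\begin{equation}\label{eq:gap}
\Bigl\|\sum_{i=1}^N\pi(t_i)\Bigr\|\leq \frac N{10}=d .
\end{equation}

Next we choose some scalars. Let $\omega_1,\dots,\omega_N$ be complex roots of
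unity whose orders are distinct primes, and let
$O=\bbZ[\omega_1,\dots,\omega_N]$. This ring is a free abelian group of finite
rank $m$. For $i\neq j$, the order of $\omega_i\omega_j^{-1}$ is not a prime
power, so $\omega_i-\omega_j$ is a unit of $O$ \cite[Proposition 2.8]{Wa}. Thus
every square Vandermonde matrix built from distinct $\omega_i$ is invertible
over $O$. This has two consequences for an arbitrary $O$--module $V$.
\begin{enumerate}[label=(V\arabic*)]
\item If $c_0,\dots,c_{2d-1}\in V$ are not all zero, then
$\sum_k\omega_i^kc_k=0$ for fewer than $2d$ indices $i$.
\item If at least one and at most $d$ of the elements $c_1,\dots,c_N\in V$ are
non-zero, then $\sum_i\omega_i^jc_i\neq0$ for some $j$ with $0\leq j<d$.
\end{enumerate}

Put $L=O\otimes_\bbZ\Lambda$. A basis of $O$ identifies $L$ with $\Lambda^m$ as
a right $\Lambda$--module, and the component at $x\in\Omega$ corresponds to the
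$O$--submodule $O\otimes\Lambda^x$. Define $\Phi\colon L^{2d}\to L^d$ as
follows. For $\eta=(\eta^0,\dots,\eta^{2d-1})$, the $j$-th coordinate of
$\Phi\eta$ is
\[
(\Phi\eta)^j=\sum_{i=1}^N\ \sum_{k=0}^{2d-1}\omega_i^{\,j+k}\,\bar t_i\,\eta^k ,
\qquad 0\leq j<d .
\]
This is a map of right $\Lambda$--modules. We claim that
\begin{equation}\label{eq:expand}
|\Phi\eta|\geq7|\eta|\qquad\text{for all }\eta\in L^{2d}.
\end{equation}

Let $S=\supp\eta$. For $s\in\Omega$ and $1\leq i\leq N$, put
$c(s,i)=\sum_k\omega_i^k(\eta^k)_s$. Call the pair $(s,i)$ \emph{active} if
$c(s,i)\neq0$, and say that it \emph{lands} at the point $t_is$. Every active
pair has $s\in S$. By (V1), there are at least $(N-2d)|\eta|=8d|\eta|$ active
pairs. The component of $(\Phi\eta)^j$ at a point $x$ is
\[
\sum_{i=1}^N\omega_i^{\,j}\ \bar t_i\,c(t_i^{-1}x,i).
\]
Since the $\bar t_i$ are units, (V2) shows that $x\in\supp\Phi\eta$ whenever at
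least one and at most $d$ active pairs land at $x$.

The number of active pairs landing at $x$ is at most $\nu(x)$, where
$\nu=\sum_i\pi(t_i)1_S$. By \eqref{eq:gap}, $\sum_x\nu(x)^2\leq d^2|\eta|$. So
the number of active pairs landing at points with $\nu(x)>d$ is at most
\[
\sum_{\nu(x)>d}\nu(x)\leq\frac1d\sum_x\nu(x)^2\leq d|\eta| .
\]
At least $7d|\eta|$ active pairs remain. Each lands at a point of
$\supp\Phi\eta$ which receives at most $d$ of them. This proves
\eqref{eq:expand}.

Finally, let $n=md$, so that $L^d=\Lambda^n$ and
$L^{2d}=\Lambda^n\oplus\Lambda^n$. Then $\Phi(y,y')=uy+vy'$ for some
$u,v\in M_n(\Lambda)$. The support of $(y,y')$ has at least $(|y|+|y'|)/2$
points, so the proposition follows from \eqref{eq:expand}.
\end{proof}

As with free groups, two players give infinitely many. Put $w_k=u^{k-1}v$ for
$k\geq1$. Then
\begin{equation}\label{eq:many}
\Bigl|\sum_kw_ky_k\Bigr|\geq3\sum_k|y_k|
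\end{equation}
for all $y_1,y_2,\ldots\in\Lambda^n$ of which only finitely many are non-zero.
This follows from Proposition \ref{prop:pair} by induction on the largest $k$
with $y_k\neq0$, since
$\sum_{k\geq1}w_ky_k=u\bigl(\sum_{k\geq2}w_{k-1}y_k\bigr)+vy_1$.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $I_1,I_2,\dots$ be insulated ideals. For each $k$, Proposition
\ref{prop:insulated} provides finitely many elements $b_{k,i}\in I_k$ such that
$\sum_i|b_{k,i}y|\geq|y|$ for all $y\in\Lambda^n$. Assign distinct positive
integers $\sigma(k,i)$ to the pairs $(k,i)$, and put
\[
e_k=\sum_iw_{\sigma(k,i)}\,b_{k,i}\in M_n(I_k).
\]
Let $y_1,y_2,\ldots\in\Lambda^n$, with only finitely many non-zero. By
\eqref{eq:many},
\[
\Bigl|\sum_ke_ky_k\Bigr|\geq3\sum_{k,i}|b_{k,i}y_k|\geq3\sum_k|y_k| .
\]
By the triangle inequality,
\[
\Bigl|\sum_k(1-e_k)y_k\Bigr|\geq2\sum_k|y_k| .
\]
So the submodule $P=\sum_k(1-e_k)\Lambda^n$ contains no vector whose support has
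exactly one point. In particular it does not contain the first basis vector, and
$P\neq\Lambda^n$.

The right module $\Lambda^n/P$ is non-zero and finitely generated, so it has a
simple quotient $Q$. Every $y\in\Lambda^n$ is congruent modulo $P$ to $e_ky$.
The coordinates of $e_ky$ lie in $I_k$, so $e_ky\in\Lambda^nI_k$. Therefore
$QI_k=Q\neq0$ for all $k$. This is the first assertion.

It follows that $J(\Lambda)$ is never insulated. If $\Lambda$ is strongly prime,
this forces $J(\Lambda)=0$. If $\Lambda$ is also countable, apply the first
assertion to the ideals generated by its non-zero elements. The resulting simple
module is faithful.
\end{proof}

The argument uses non-amenability in an essential way, and it says nothing about
ideals that are not insulated. The semiprimitivity problem over $\bbQ$ therefore
remains open for amenable groups, and for non-amenable groups whose rational
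group algebra is not strongly prime. There are groups with trivial amenable
radical that are not $C^*$--simple \cite{LB}. Is $KG$ primitive for every
non-trivial countable group with trivial amenable radical? Is $\bbQ G$
semiprimitive for every non-amenable group?

\section{Faithful simple modules}

To apply Theorem \ref{main2}, we need to recognize strongly prime crossed
products. For this it is enough to look at a single amenable subgroup.

\begin{thm}\label{thm:stabilizer}
Let $\Lambda$ be a crossed product over a non-amenable group $G$, and let $H$ be
the stabilizer of a point of the Furstenberg boundary of $G$. If $\Lambda_H$ is
strongly prime, then so is $\Lambda$. In this case $\Lambda$ is semiprimitive,
and it is primitive if it is countable.
\end{thm}

\begin{proof}
Let $I$ be a non-zero ideal of $\Lambda$. The projection $\Lambda\to\Lambda_H$
is a map of $\Lambda_H$--bimodules, so the image of $I$ is an ideal of
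$\Lambda_H$. This image is non-zero: after multiplying a non-zero element of $I$
by a suitable unit $\bar g$, we may assume that its part of degree $1$ is
non-zero. As $\Lambda_H$ is strongly prime, $I$ satisfies condition (2) of
Proposition \ref{prop:insulated}, so $I$ is insulated. The last sentence follows
from Theorem \ref{main2}.
\end{proof}

For uncountable fields we use a theorem of Passman \cite[Theorem 2]{P1}: if all
non-trivial conjugacy classes of $G$ are infinite and $K_0G$ is primitive for a
field $K_0$, then $KG$ is primitive for every field $K\supset K_0$.

\begin{proof}[Proof of Theorem \ref{main1}]
A non-trivial $C^*$--simple group has trivial amenable radical. Hence it is
non-amenable and its non-trivial conjugacy classes are infinite. By (B4), the
stabilizer $H$ is trivial. For $\Lambda=RG$ we thus have $\Lambda_H=R$, which is
a domain. Theorem \ref{thm:stabilizer} gives (1), and it gives (2) when $R$ is
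countable. If $R$ is an arbitrary field, apply this to its prime field and then
use Passman's theorem.
\end{proof}

The same proof applies to every crossed product over a non-trivial
$C^*$--simple group whose subring $\Lambda_1$ is strongly prime. We use this in
the second part of the next proof. We also need two published results.
\begin{itemize}
\item The algebra $KG$ is prime if and only if $G$ has no non-trivial finite
normal subgroup \cite{Co}.
\item Let $N$ be an elementary amenable group whose finite subgroups have
bounded order, and which has no non-trivial finite normal subgroup. Then $KN$ is
an order in a simple Artinian ring \cite{KLM}. In particular every non-zero
ideal of $KN$ contains a non-zero-divisor, so $KN$ is strongly prime.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{main3}]
Part (1) follows from Theorem \ref{thm:stabilizer} and (B2). Recall that group
algebras of left-orderable groups are domains.

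We turn to (2). Primitive rings are prime, which gives one implication. For the
other, assume that $G$ has no non-trivial finite normal subgroup, and let $N$ be
its amenable radical. By the Tits alternative, $N$ is virtually solvable. So is
its Zariski closure $\overline N$, which is normalized by $G$. Hence
$G\cap\overline N=N$, and $G/N$ embeds in the linear algebraic group
$\overline G/\overline N$. Thus $G/N$ is a non-trivial linear group with trivial
amenable radical. Such groups are $C^*$--simple \cite[Theorem 1.6]{BKKO}.

By Selberg's lemma, the finite subgroups of $G$ have bounded order. Therefore
$N$ has a largest finite normal subgroup. It is normal in $G$, and hence
trivial. It follows that $KN$ is strongly prime. Now $KG$ is a crossed product
over $G/N$ with $\Lambda_1=KN$, so Theorem \ref{thm:stabilizer} and (B4) show
that it is primitive.

For (3), note that $KG$ has only countably many finite subsets. By Theorem
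\ref{main2}, there is a simple module whose annihilator $I$ is not insulated.
Suppose that this module is finite-dimensional. Since $G$ is non-amenable, it
has an infinite finitely generated subgroup $G_0$. The ideal $I_0=I\cap KG_0$
has finite codimension in the finitely generated algebra $KG_0$, so it is
generated as a left ideal by a finite set $A$. If $y\in KG$ and $Ay=0$, then
$KG_0\,y$ is finite-dimensional. As $G_0$ is infinite and acts freely on $G$,
this forces $y=0$. So $I$ is insulated, a contradiction.
\end{proof}

The remark about augmentation ideals made in the introduction needs no
countability assumption. If $s_1,\dots,s_q$ generate an infinite subgroup of
$G$, then the elements $1-s_j$ have zero common right annihilator in $KG$. So
for non-amenable $G$ the augmentation ideal is insulated, and by Theorem
\ref{main2} it is not contained in $J(KG)$.

\section{Radicals}

We have seen that expansion of supports makes the radical small. In the other
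direction, slow growth can make it large. Recall that an ideal is \emph{locally
nilpotent} if each of its finite subsets generates a nilpotent subring (without
unit). Such an ideal lies in the Jacobson radical.

\begin{prop}\label{prop:growth}
Let $G$ be a finitely generated group of subexponential growth, let $N$ be an
elementary abelian normal $p$--subgroup, and let $K$ be a field of
characteristic $p$. Then the kernel of $KG\to K[G/N]$ is locally nilpotent.
\end{prop}

\begin{proof}
The kernel is spanned by the elements $(1-a)g$ with $a\in N$ and $g\in G$. Fix a
finite set of such elements. It suffices to show that all sufficiently long
products of them vanish. A product of length $n$ can be written as
\[
(1-a_1)g_1\cdots(1-a_n)g_n=(1-b_1)\cdots(1-b_n)\,g_1\cdots g_n ,
\]
where $b_i=(g_1\cdots g_{i-1})\,a_i\,(g_1\cdots g_{i-1})^{-1}\in N$. The $b_i$
generate a group $B\simeq(\bbZ/p\bbZ)^r$. We have
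$KB\simeq K[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p)$, so every product of more than
$r(p-1)$ elements of the augmentation ideal of $KB$ is zero.

Suppose that our product is non-zero. Then $r\geq n/(p-1)$. Consider the group
elements
\[
a_1^{\epsilon_1}g_1\cdots a_n^{\epsilon_n}g_n
=b_1^{\epsilon_1}\cdots b_n^{\epsilon_n}\,g_1\cdots g_n ,
\qquad\epsilon_i\in\{0,1\}.
\]
Some $r$ of the $b_i$ form a basis of $B$, so at least $2^r$ of these elements
are distinct. They all have word length at most $Cn$, where $C$ depends only on
the finite set we fixed. Thus the ball of radius $Cn$ in $G$ has at least
$2^{n/(p-1)}$ elements. This is impossible for large $n$.
\end{proof}

Let $\Gamma$ be the first Grigorchuk group, acting on the boundary of the binary
rooted tree, and let $Y$ be the orbit of the ray $1^\infty$. The set $Y$ is
infinite, and $\Gamma$ acts on it faithfully and transitively. Bartholdi and
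Erschler \cite{BE} proved that, for every non-trivial finite group $A$, the
permutational wreath product $\bigl(\bigoplus_YA\bigr)\rtimes\Gamma$ is a
finitely generated group of intermediate growth.

\begin{proof}[Proof of Theorem \ref{main4}]
Let $N=\bigoplus_Y\bbZ/p\bbZ$ and $W=N\rtimes\Gamma$. By Proposition
\ref{prop:growth}, the kernel of $KW\to K\Gamma$ is a non-zero locally nilpotent
ideal. Hence $J(KW)\neq0$.

Let $F$ be a finite normal subgroup of $W$. The supports in $Y$ of the elements
of $F\cap N$ form a finite $\Gamma$--invariant set, which must be empty. So
$F\cap N$ is trivial, and therefore $F$ centralizes $N$. Since $\Gamma$ acts
faithfully on $Y$, the centralizer of $N$ is $N$ itself. Thus $F$ is trivial,
and $KW$ is prime by \cite{Co}.
\end{proof}

A prime ring has no non-zero nilpotent ideal, so $W$ is a counterexample to
Passman's conjecture. A non-amenable counterexample is the product $W\times F_2$
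with a free group of rank two. This group has no non-trivial finite normal
subgroup. The kernel of $K[W\times F_2]\to K[\Gamma\times F_2]$ is still locally
nilpotent, because $F_2$ commutes with $KW$. Hence $K[W\times F_2]$ is prime but
not semiprimitive, and strong primeness cannot be replaced by primeness in
Theorem \ref{main2}.

\end{document}
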